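\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}
\title{On singular systems of quadratic forms in integer and prime variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every semistable system of $R$ quadratic forms in $n\ge4R+1$ variables over a number field satisfies the smooth Hasse principle and weak approximation. Over $\Q$ we obtain the Hardy--Littlewood formula with a power saving. Kim and Yeon recently reached this number of variables for smooth complete intersections. A semistable system may be very singular, and may contain forms of rank $5$ however large $R$ is. For such systems the asymptotic formula can fail when $n=4R$. We also count the solutions of a general system in which $k$ of the variables are prime, provided that $n\ge4R+1+k/2$. In particular, $8R+2$ variables suffice for all of them to be prime.
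\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the circle method for systems of quadratic equations which need not be nonsingular. Let $Q=(Q_1,\dots,Q_R)$ be quadratic forms in $n$ variables over a field of characteristic zero, and write $Q_i(x)=\frac12x^{\intercal}A_ix$ with $A_i$ symmetric. Let $\mathcal Z^{\rm ns}\subset\mathbb P^{n-1}$ be the locus of common zeros at which the Jacobian matrix has rank $R$.

The group $\mathrm{SL}_R\times\mathrm{SL}_n$ acts on such systems. We call $Q$ \emph{semistable} if some homogeneous invariant of positive degree does not vanish at $Q$. A smooth complete intersection is semistable, since its discriminant is nonzero. Our first result allows any invariant in place of the discriminant.

\begin{thm}\label{t:hasse}
Let $Q$ be a semistable system of $R$ quadratic forms in $n\ge4R+1$ variables over a number field $K$. Suppose that $\mathcal Z^{\rm ns}(K_v)\ne\emptyset$ for every place $v$. Then $\mathcal Z^{\rm ns}(K)$ is nonempty, and it is dense in $\prod_{v\in S}\mathcal Z^{\rm ns}(K_v)$ for every finite set $S$ of places.
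\end{thm}

An arbitrary system with $n\ge4R+1$ either has a nontrivial zero over $K$, or restricts on some $K$-subspace to a semistable system with more than four variables per form; see Lemma~\ref{l:reduce}.

The quantitative results need only a rank condition. Let $C=(C_1,\dots,C_R)$ be real $m\times m$ matrices, and put $C_\xi=\sum\xi_iC_i$. For a subspace $U\subset\R^R$ define
\[
\nu(U)=\min\{\codim X+\codim Y:\ y^{\intercal}C_\xi x=0\ \text{ for all }\xi\in U,\ x\in X,\ y\in Y\},
\]
where $X,Y$ run over the subspaces of $\R^m$. This is the non-commutative rank of $\{C_\xi:\xi\in U\}$; see \cite{FR04}. It is at least the rank of every member of this space. Set
\[
\mu(C)=\min_{U\ne0}\frac{\nu(U)}{\dim U}.
\]
For a semistable system with rational coefficients we have $\mu(A)=n/R$, by Lemma~\ref{l:ss}.

Now let $F_1,\dots,F_R\in\Z[x]$ be quadratic polynomials with quadratic parts $Q_1,\dots,Q_R$. Fix a box $\mathcal B\subset\R^n$ with sides parallel to the axes and of length at most $1$. For $t\in\Z^R$ let $N(T,t)$ be the number of $x\in\Z^n\cap T\mathcal B$ with $F(x)=t$.

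\begin{thm}\label{t:count}
Suppose that $\mu(A)>4$. This holds in particular if $Q$ is semistable and $n\ge4R+1$. Then there is $\delta>0$ such that, uniformly in $t$,
\[
N(T,t)=\mathfrak S(t)\,\mathfrak J(t/T^2)\,T^{n-2R}+O(T^{n-2R-\delta}),
\]
where $\mathfrak S$ and $\mathfrak J$ are given by \eqref{e:SJ}. We have $\mathfrak S(t)>0$ if $F(x)=t$ has a nonsingular solution in every $\Z_p^n$. We have $\mathfrak J(\tau)>0$ if $Q(x)=\tau$ has a nonsingular solution in the interior of $\mathcal B$.
\end{thm}

We can also require some of the variables to be prime. Let $\mathcal P\subset\{1,\dots,n\}$, and assume that $x_i\ge0$ on $\mathcal B$ for $i\in\mathcal P$. Let $N_{\mathcal P}(T,t)$ count the solutions as above in which $x_i$ is prime for all $i\in\mathcal P$, each with weight $\prod_{i\in\mathcal P}\log x_i$.

\begin{thm}\label{t:primes}
Let $I,J\subset\{1,\dots,n\}$ satisfy $|I|=|J|$ and $I\cap J\cap\mathcal P=\emptyset$. Let $C_i$ be the $I\times J$ submatrix of $A_i$, and suppose that $\mu(C)>4$. Then for every $B>0$, uniformly in $t$,
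\[
N_{\mathcal P}(T,t)=\mathfrak S_{\mathcal P}(t)\,\mathfrak J(t/T^2)\,T^{n-2R}+O_B\bigl(T^{n-2R}(\log T)^{-B}\bigr).
\]
We have $\mathfrak S_{\mathcal P}(t)>0$ if, for every $p$, the system $F(x)=t$ has a nonsingular solution in $\Z_p^n$ with $x_i\in\Z_p^\times$ for $i\in\mathcal P$. If
\[
n\ge4R+1+|\mathcal P|/2,
\]
then the hypothesis holds, for suitable $I$ and $J$, on a nonempty Zariski open set of systems $Q$.
\end{thm}

Thus each prime variable costs half a variable, and all the variables may be prime once $n\ge8R+2$. In that range the hypothesis holds for every smooth complete intersection after a general unimodular change of variables; see Example~\ref{x:general}.

We now review earlier work. Birch \cite{B62} obtained the asymptotic formula when $n>2R(R+1)+\sigma$, where $\sigma$ is the dimension of his singular locus. Dietmann \cite{D15} and Schindler \cite{S15} replaced this by a condition on the ranks in the rational pencil. Rydin Myerson \cite{RM18} showed that $n\ge9R$ suffices for smooth complete intersections, and Kim and Yeon \cite{KY26} lowered this to $4R+1$. Each of these theorems requires \emph{every} nonzero rational member of the pencil to have rank growing with $R$. For Theorem~\ref{t:count} it is enough that each $j$-dimensional subspace of the real pencil contains \emph{one} form of rank greater than $4j$. The theorem contains \cite[Theorem 1.3]{KY26}. It also covers the classical range for representations of one quadratic form by another (Example~\ref{x:frames}), and the condition $\mu>4$ cannot be weakened to $\mu\ge4$ (Example~\ref{x:sharp}).

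Systems in prime variables were treated by Cook and Magyar \cite{CM14}, and Liu and Zhao \cite{LZ23} reduced the number of variables to the order $R^5$. For $R=1$, with all variables prime, Theorem~\ref{t:primes} is essentially the ten-variable theorem of Liu \cite{L11}. Better results are known in that case \cite{Z16,G25,Q26}.

Two natural goals are not reached here. We do not go below $4R+1$ variables for smooth systems. Nor do we remove the $p$-adic hypothesis, so Conjecture~1.1 of \cite{KY26} is not settled by this paper.

\subsection{Method and relation to previous work}
The framework is that of Kim and Yeon. Exponential sums are bounded by the height of a lattice, and small moments of the height are estimated by the Margulis inequalities of Eskin, Margulis and Mozes \cite{EMM98}. These inequalities need, as input, an estimate for a single vector in an exterior power. In \cite{KY26} that estimate comes from smoothness, through dimension bounds and complex singularity exponents.

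The new step is a different proof of this input. We follow a subspace under the diagonal flow. Apart from boundedly many moments, it lies close to a fixed point of the flow. Near a fixed point, the perturbations of the frequency which preserve its behaviour satisfy a \emph{linear} condition, and $\mu$ bounds the dimension of the space of solutions. Counting cubes scale by scale then gives the estimate. Such counting is familiar from work on divergent trajectories \cite{KKLM17,DFSU24}. The argument does not use the symmetry of the matrices. It therefore applies to off-diagonal blocks, which leads to the result on primes.

The idea of taking semistability as the hypothesis comes from the work of Dietmann and Wooley \cite{DW26} on cubic systems. Lemma~\ref{l:reduce} is their reduction, transposed to degree two.

\subsection{Organization of the paper}
Section~\ref{s:prelim} contains the algebraic preliminaries and the Weyl bound, and states the moment estimate, Proposition~\ref{p:moment}. Section~\ref{s:circle} derives the theorems from it. Section~\ref{s:moment} reduces the moment estimate to Proposition~\ref{p:vector}, which is proved in Section~\ref{s:vector}. Section~\ref{s:ex} gives examples.

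\section{Preliminaries and outline of the proof}\label{s:prelim}

We write $e(z)=e^{2\pi iz}$. The supremum norm is $|\cdot|$, the Euclidean norm is $\|\cdot\|$, and $|\cdot|_{\Z}$ is the supremum distance to the nearest integer vector. Implied constants may depend on $F$ and $\mathcal B$.

\subsection{Semistability}

\begin{lem}\label{l:ss}
Let $Q$ be a semistable system over $\C$. Let $U\subset\C^R$ and $X,Y\subset\C^n$ be subspaces such that $y^{\intercal}A_\xi x$ vanishes on $U\times X\times Y$. Then
\[
\codim X+\codim Y\ge\frac nR\dim U.
\]
The same inequality holds for a union, in disjoint sets of variables, of several semistable systems of $R$ forms in $n$ variables.
\end{lem}

\begin{proof}
By symmetry we may replace $X,Y$ by $X\cap Y$ and $X+Y$. So assume that $X\subset Y$, and choose a basis adapted to this flag. Give the variables weight $b_l=-1$ on $X$, weight $0$ on $Y/X$, and weight $1$ on $\C^n/Y$. Choose a basis of $\C^R$ adapted to $U$. Give the forms from $U$ weight $a_i=0$ and the others weight $2$.

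The system $(z^{a_i}Q_i(z^{b_1}x_1,\dots,z^{b_n}x_n))_i$ stays bounded as $z\to0^+$. An invariant of degree $D$ is multiplied by $z$ to the power $D(\frac1R\sum a_i+\frac2n\sum b_l)$. Since some invariant is nonzero, we obtain
\[
\frac{R-\dim U}{R}+\frac{\codim Y-\dim X}{n}\ge0,
\]
which is the first assertion.

For a union of $g$ systems, let $(z_\sigma)\in(\C^\times)^g$ scale the variables of the $\sigma$th system by $z_\sigma$ and its frequencies by $z_\sigma^{-2}$. This torus acts on the projective variety of admissible triples $(U,X,Y)$ of given dimensions. If that variety is nonempty, it has a fixed point. A fixed triple is a direct sum of triples for the individual systems, and we add the inequalities for these.
\end{proof}

Taking $U=\R^R$, $X=0$ and $Y=\R^n$ shows that always $\mu(A)\le n/R$. Hence equality holds for semistable systems.

\begin{lem}\label{l:reduce}
Let $Q$ be any system of $R$ quadratic forms in $n$ variables over a number field $K$, with no nontrivial zero in $K^n$. Then on some subspace of $K^n$, of dimension $n'$, the restricted forms span a semistable system of $R'$ forms with $n'/R'\ge n/R$.
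\end{lem}

\begin{proof}
We follow \cite[Lemma 3.2 and Proposition 3.3]{DW26}. Choose a nonzero subspace maximizing $n'/R'$, and suppose that the restricted system is unstable. By Kempf's theorem \cite[Corollary 4.3]{K78}, there are bases over $K$ and integers $a_i,b_l$ with $\sum a_i=\sum b_l=0$ such that $a_i+b_l+b_{l'}>0$ whenever $x_lx_{l'}$ occurs in the $i$th form.

Put $w_l=b_l-\min b$, and let $c_i$ be the least value of $w_l+w_{l'}$ over the monomials of the $i$th form. Then $\sum c_i>(2R'/n')\sum w_l$. Integrating over $z\ge0$, we find a value of $z$ with
\[
\#\{i:c_i>2z\}/R'>\#\{l:w_l>z\}/n'.
\]
The forms counted on the left vanish when the variables counted on the right are set to zero. This gives a nonzero subspace with a larger ratio, a contradiction.
\end{proof}

\subsection{Exponential sums}
From now on we work in the setting of Theorem~\ref{t:primes}, and put $m=|I|=|J|$ and $\mu=\mu(C)$. Theorem~\ref{t:count} corresponds to $I=J=\{1,\dots,n\}$ and $\mathcal P=\emptyset$. Define
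\begin{align*}
\rho(\xi;T)&=T^{-m}\,\#\{h\in\Z^m:\ |h|\le T,\ |C_\xi h|_{\Z}\le1/T\},\\
g(a/q)&=q^{-m}\,\#\{h\bmod q:\ C_ah\equiv0\bmod q\},\\
g_\infty(\gamma)&=\operatorname{vol}\{h\in\R^m:\ |h|\le1,\ |C_\gamma h|\le1\}.
\end{align*}

\begin{lem}\label{l:weyl}
Let $f(x)=\prod f_i(x_i)$, where $|f_i|\le1$ for all $i$ and $f_i=1$ for $i\in I\cap J$. Then, for $T\ge2$,
\[
\Bigl|\sum_{x\in\Z^n\cap T\mathcal B}f(x)e(\xi\cdot F(x))\Bigr|\ll T^n(\log T)^{n}\rho(\xi;T)^{1/2}.
\]
If the $f_i$ are periodic modulo $q$, then
\[
\Bigl|\sum_{x\bmod q}f(x)e(a\cdot F(x)/q)\Bigr|\le q^ng(a/q)^{1/2}.
\]
\end{lem}

\begin{proof}
By fixing the variables outside $I\cup J$, we may assume that there are none. Write $x=(y,z,w)$, with the three blocks indexed by $I\setminus J$, $J\setminus I$ and $I\cap J$. The first two blocks have length $n-m$.

Apply Cauchy's inequality in $y$, which removes the weights on $y$. On expanding the square we get two copies $(z,w)$ and $(z,w)+h$, where $h\in\Z^J$ and $|h|\le T$. For fixed $z$ and $h$, the pair $(y,w)$ runs over a box and carries no weight. The phase is linear in $(y,w)$, with coefficient vector $C_\xi h$. The square of the sum is therefore
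\[
\ll T^{2(n-m)}\sum_{|h|\le T}\prod_{i\in I}\min\bigl(T,|(C_\xi h)_i|_{\Z}^{-1}\bigr).
\]
Split the range of $h$ into $2^m$ boxes of side $T$. By taking differences, each box contains at most $T^m\rho(\xi;T)$ vectors $h$ for which $C_\xi h$ lies in a given cube of side $1/T$ modulo $\Z^m$. Summing over these cubes shows that the sum over $h$ is $O((T\log T)^mT^m\rho(\xi;T))$. This proves the first bound. The second follows from the same differencing and orthogonality modulo $q$.
\end{proof}

\subsection{Height functions}
For a unimodular lattice $\Lambda\subset\R^{2m}$ and a $\Lambda$-rational subspace $V$, let $d(V)$ be the covolume of $V\cap\Lambda$ in $V$. Put
\[
\alpha_k(\Lambda)=\max_{\dim V=k}d(V)^{-1},\qquad\alpha(\Lambda)=\max_{0\le k\le2m}\alpha_k(\Lambda),
\]
so that $\alpha_0=\alpha_{2m}=1$. Set
\[
a(t)=\begin{pmatrix}e^t\mathrm{Id}_m&0\\0&e^{-t}\mathrm{Id}_m\end{pmatrix},\qquad
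u(\xi)=\begin{pmatrix}\mathrm{Id}_m&C_\xi\\0&\mathrm{Id}_m\end{pmatrix},
\]
and $\Lambda_{T,\xi}=a(\log T)u(\xi)\Z^{2m}$. Note that
\begin{equation}\label{e:conj}
a(t)u(\xi)a(-t)=u(e^{2t}\xi).
\end{equation}
A fixed bounded set contains $O(\alpha(\Lambda))$ points of $\Lambda$; see \cite[Lemma 3.1]{EMM98}. Hence
\begin{equation}\label{e:lip}
\rho(\xi;T)\ll T^{-m}\alpha(\Lambda_{T,\xi}).
\end{equation}

\begin{prop}\label{p:moment}
Let $C_1,\dots,C_R$ be integer $m\times m$ matrices with $\mu=\mu(C)>0$, and put $\lambda=2/\mu$. Then for all $\varepsilon>0$ and $T\ge1$,
\[
\int_{[0,1]^R}\alpha(\Lambda_{T,\xi})^\lambda\,d\xi\ll_\varepsilon T^{\lambda m-2R+\varepsilon}.
\]
\end{prop}

\subsection{Outline of the proof}
The exponential sum is bounded by $\rho^{1/2}$, and the condition $\mu>4$ says exactly that $\lambda<1/2$. The spare power of $\rho$ gives a saving on the minor arcs. For primes the major arcs must be logarithmically small, so the factor $T^\varepsilon$ has to be removed. We do this by observing that near a rational point $\rho$ is essentially independent of $T$. Proposition~\ref{p:moment} can then be applied at a much smaller scale.

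\section{The circle method}\label{s:circle}

Let $T\ge T_1$, where $T_1$ is a large constant, and let $1\le P\le T^{1/4}$. Define $\mathfrak M(P)\subset\R^R/\Z^R$ to be the set of points
\[
\xi=a/q+\gamma/T^2,\qquad q\le P,\quad\gcd(a_1,\dots,a_R,q)=1,\quad|\gamma|\le P.
\]
This representation is unique modulo $\Z^R$. Let $\mathfrak m(P)$ be the complement of $\mathfrak M(P)$. Sums $\sum_a^*$ run over $a\bmod q$ with $\gcd(a_1,\dots,a_R,q)=1$.

\begin{lem}\label{l:point}
\textup{(i)} On $\mathfrak M(P)$ we have $\rho(\xi;T)\asymp g(a/q)g_\infty(\gamma)$.

\textup{(ii)} On $\mathfrak m(P)$ we have $\rho(\xi;T)\ll P^{-1/R}$.
\end{lem}

\begin{proof}
(i) For $|h|\le T$ we have $|C_\gamma h|/T^2\ll T^{-3/4}$, which is much smaller than $1/q$. So $|C_\xi h|_{\Z}\le1/T$ holds if and only if $C_ah\equiv0\bmod q$ and $|C_\gamma h|\le T$. The symmetric convex body $\{|h|\le T,\ |C_\gamma h|\le T\}$ contains $[-2q,2q]^m$. It therefore contains $\asymp T^mg_\infty(\gamma)q^{-m}$ points of each residue class modulo $q$.

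(ii) Suppose that $\rho(\xi;T)\ge1/H$, where $1\le H\le T^{1/4}$, and let $\theta$ be an entry of $C_\xi$. On restricting $h$ to a suitable line parallel to a coordinate axis, we find a real number $\theta_0$ and $\gg T/H$ integers $x\in[-T,T]$ with $|\theta x+\theta_0|_{\Z}\le1/T$. Two of them differ by a positive integer $r\ll H$. Write $r\theta=b+\beta$, with $b\in\Z$ and $|\beta|\le2/T$.

Some class modulo $r$ contains $\gg T/(Hr)\gg T^{1/2}$ of these integers. Along this class, $\theta x$ moves modulo $1$ in steps of $\beta$, through a total distance at most $4$. Hence either $\beta=0$ or $T/(Hr)\ll1+(T|\beta|)^{-1}$. In both cases $|\theta-b/r|\ll H/T^2$.

Since $\mu>0$, the matrices $C_i$ are linearly independent. So $\xi$ is a fixed rational linear function of $R$ of the entries of $C_\xi$. It follows that $\xi=a/q+O(H/T^2)$ with $q\ll H^R$. If $H$ is a small enough constant multiple of $P^{1/R}$, this places $\xi$ in $\mathfrak M(P)$. If that choice gives $H<1$, the claim is trivial, because $\rho\ll1$.
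\end{proof}

\subsection{Minor arcs analysis}

\begin{lem}\label{l:minor}
If $\mu>4$, there is $\delta>0$ such that for all $P\ge1$,
\begin{equation}\label{e:tail}
\sum_{q\ge1}\sideset{}{^*}\sum_a\int_{\max(q,|\gamma|)>P}\bigl(g(a/q)g_\infty(\gamma)\bigr)^{1/2}\,d\gamma\ll P^{-\delta}.
\end{equation}
Moreover, for $1\le P\le T^{1/4}$,
\begin{equation}\label{e:minor}
\int_{\mathfrak m(P)}\rho(\xi;T)^{1/2}\,d\xi\ll T^{-2R}P^{-\delta}.
\end{equation}
\end{lem}

\begin{proof}
Put $2\delta=(\frac12-\lambda)/R$. By Lemma~\ref{l:point}(ii), \eqref{e:lip} and Proposition~\ref{p:moment},
\begin{equation}\label{e:weak}
\int_{\mathfrak m(P)}\rho^{1/2}\le\sup_{\mathfrak m(P)}\rho^{1/2-\lambda}\int_{[0,1]^R}\rho^\lambda\ll P^{-2\delta}T^{-2R+\delta/4}.
\end{equation}
Given $P$, apply this with $T=T_1(2P)^4$, and keep only the set $\mathfrak M(2P)\setminus\mathfrak M(P)$. By Lemma~\ref{l:point}(i), the part of \eqref{e:tail} with $P<\max(q,|\gamma|)\le2P$ is $O(P^{-\delta})$. A dyadic summation proves \eqref{e:tail}.

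For \eqref{e:minor}, use \eqref{e:weak} on $\mathfrak m(T^{1/4})$. On $\mathfrak M(T^{1/4})\setminus\mathfrak M(P)$, use Lemma~\ref{l:point}(i) and \eqref{e:tail}.
\end{proof}

\subsection{Major arcs analysis}
Let $\mathcal U_q$ be the set of $x\bmod q$ with $\gcd(x_i,q)=1$ for $i\in\mathcal P$. Put
\[
S_q(a)=\frac1{|\mathcal U_q|}\sum_{x\in\mathcal U_q}e(a\cdot F(x)/q),\qquad
\mathcal I(\gamma)=\int_{\mathcal B}e(\gamma\cdot Q(x))\,dx,
\]
and
\begin{equation}\label{e:SJ}
\mathfrak S_{\mathcal P}(t)=\sum_{q\ge1}\sideset{}{^*}\sum_aS_q(a)e(-a\cdot t/q),\qquad
\mathfrak J(\tau)=\int_{\R^R}\mathcal I(\gamma)e(-\gamma\cdot\tau)\,d\gamma.
\end{equation}
We write $\mathfrak S=\mathfrak S_\emptyset$.

Let $S(\xi)$ be the sum of $e(\xi\cdot F(x))\prod_{i\in\mathcal P}\log x_i$ over those $x\in\Z^n\cap T\mathcal B$ with $x_i$ prime for $i\in\mathcal P$. On $\mathfrak M(P)$, splitting into classes modulo $q$ and summing by parts gives
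\begin{equation}\label{e:approx}
S(\xi)=S_q(a)\mathcal I(\gamma)T^n+E.
\end{equation}
If $\mathcal P=\emptyset$, then $E\ll q(1+|\gamma|)T^{n-1}$, as in \cite[Lemma 5.1]{B62}. If $P$ is a fixed power of $\log T$, then $E\ll_BT^n(\log T)^{-B}$ for every $B$ and every $\mathcal P$, by the Siegel--Walfisz theorem. The terms of $F$ of degree below two change the archimedean phase by $O(|\gamma|/T)$, which is absorbed in $E$.

\begin{lem}\label{l:major}
Suppose that $\mu>4$. The series and the integral in \eqref{e:SJ} converge absolutely. The ranges $q>P$ and $|\gamma|>P$ contribute $O(P^{-\delta/2})$ in absolute value. The positivity assertions in Theorems~\ref{t:count} and~\ref{t:primes} hold.
\end{lem}

\begin{proof}
Lemma~\ref{l:weyl} gives $|S_q(a)|\le(q/\varphi(q))^ng(a/q)^{1/2}$. We have $g_\infty(\gamma)\asymp1$ for $|\gamma|\le1$. So \eqref{e:tail}, applied in dyadic ranges, proves the assertion about the series.

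For the integral, take $T=T_1(2+|\gamma|)^{n+4}$ and use \eqref{e:approx} with $q=1$ and $\mathcal P=\emptyset$. We have $g_\infty(\gamma)\gg(1+|\gamma|)^{-n}$, so Lemmas~\ref{l:weyl} and~\ref{l:point}(i) give
\[
|\mathcal I(\gamma)|\ll g_\infty(\gamma)^{1/2}\bigl(\log(2+|\gamma|)\bigr)^n.
\]
Now apply the term $q=1$ of \eqref{e:tail} in dyadic ranges.

By multiplicativity and absolute convergence, $\mathfrak S_{\mathcal P}(t)=\prod_p\sigma_p$, where $\sum_p|\sigma_p-1|<\infty$ and
\[
\sigma_p=\lim_{k\to\infty}p^{kR}\,|\mathcal U_{p^k}|^{-1}\,\#\{x\in\mathcal U_{p^k}:F(x)\equiv t\bmod p^k\}.
\]
A nonsingular $p$-adic solution of the stated kind makes $\sigma_p$ positive, by Hensel's lemma.

Since $\mathcal I$ is integrable, $\mathfrak J$ is the continuous density of the image under $Q$ of Lebesgue measure on $\mathcal B$. If $Q$ is a submersion at an interior point of $\mathcal B$ lying over $\tau$, this density is bounded below near $\tau$.
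\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{t:count} and~\ref{t:primes}]
We have $N_{\mathcal P}(T,t)=\int_{[0,1]^R}S(\xi)e(-\xi\cdot t)\,d\xi$. By Lemma~\ref{l:weyl} and \eqref{e:minor}, the minor arcs contribute $O(T^{n-2R}(\log T)^{2n}P^{-\delta})$. The major arcs have measure $O(P^{2R+1}T^{-2R})$. By \eqref{e:approx} and Lemma~\ref{l:major}, they contribute
\[
\bigl(\mathfrak S_{\mathcal P}(t)\mathfrak J(t/T^2)+O(P^{-\delta/2})\bigr)T^{n-2R}+O\bigl(P^{2R+1}T^{-2R}\sup|E|\bigr).
\]
For Theorem~\ref{t:count} take $P=T^{1/(2R+4)}$. For Theorem~\ref{t:primes} take $P$ to be a large power of $\log T$.

It remains to prove the last assertion of Theorem~\ref{t:primes}. Put $m=4R+1$. We have $\max(0,2m-n)\le n-|\mathcal P|$, so there are sets $I,J$ of size $m$ with $I\cap J\cap\mathcal P=\emptyset$. Consider the condition
\begin{equation}\label{e:corank}
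\dim\{\xi\in\C^R:\operatorname{corank}C_\xi\ge s\}\le\max(R-s,0)\qquad(1\le s\le R).
\end{equation}
It is Zariski open, by semicontinuity of fibre dimension in $\mathbb P^{R-1}$. It implies that each $j$-dimensional subspace of $\R^R$, with $j\ge1$, contains a point $\xi$ with
\[
\operatorname{rank}C_\xi\ge m-R+j>4j.
\]
Hence it implies $\mu(C)>4$.

To see that \eqref{e:corank} can be satisfied, take a bijection $\pi:I\to J$ which fixes each element of $I\cap J$. Take linear forms $L_i(\xi)$, $i\in I$, any $R$ of which are independent, and put $\xi\cdot Q(x)=\sum_{i\in I}L_i(\xi)x_ix_{\pi(i)}$. The corank of $C_\xi$ is then the number of $i$ with $L_i(\xi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:hasse}]
Restriction of scalars gives a system $Q'$ of quadratic forms over $\Q$, which we scale to have integer coefficients. Over $\C$ it is equivalent to the union of the conjugates of $Q$ in disjoint sets of variables. By Lemma~\ref{l:ss} it has $\mu\ge n/R>4$.

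Nonsingular zeros of $Q$ at all the places above $p$ give a nonsingular zero $x_p$ of $Q'$ over $\Q_p$. We may take $x_p$ integral. In the same way we obtain a nonsingular real zero $x_\infty$. Choose these zeros to represent the prescribed points at the places of $S$.

Let $W$ be a product of high powers of the primes below $S$, and choose an integer vector $b$ with $b\equiv x_p\bmod W\Z_p$ for $p\mid W$. The system $F(x)=Q'(b+Wx)$ has quadratic part $W^2Q'$, and it has a nonsingular zero over every $\Z_p$. Apply Theorem~\ref{t:count} with $t=0$ and with $\mathcal B$ a small box around $x_\infty$. For large $T$ we get a zero $b+Wx$ of $Q'$ which approximates the given projective points. It is nonsingular, because its direction is close to that of $x_\infty$.
\end{proof}

\section{Proof of the main moment estimate}\label{s:moment}

Put $\omega=\lambda m-2R$. We have $\omega\ge0$, because $\mu\le m/R$. The required estimate for single vectors is the following.

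\begin{prop}\label{p:vector}
For every $\varepsilon>0$ there is $c_\varepsilon$ such that, for all $t\ge0$, all $1\le k<2m$ and all nonzero decomposable $v\in\bigwedge^k\R^{2m}$,
\[
\int_{[0,1]^R}\|a(t)u(\xi)v\|^{-\lambda}\,d\xi\le c_\varepsilon e^{(\omega+\varepsilon)t}\|v\|^{-\lambda}.
\]
\end{prop}

\begin{proof}[Proof of Proposition~\ref{p:moment}]
We argue as in \cite[Section 5]{EMM98} and \cite[Section 4]{KY26}. Fix $t$ so large that $e^{\varepsilon t}\ge\max(c_\varepsilon,2)$, and put $c=e^{(\omega+2\varepsilon)t}$. Write
\[
\mathcal Af(\Lambda)=\int_{[0,1]^R}f(a(t)u(\xi)\Lambda)\,d\xi.
\]
Let $D\ge1$ bound the norms of $(a(t)u(\xi))^{\pm1}$ on all exterior powers, for $\xi\in[0,1]^R$.

Let $0<k<2m$, and let $V$ be a subspace attaining $\alpha_k(\Lambda)$. Suppose first that every other rational subspace $V'$ of dimension $k$ has $d(V')\ge D^2d(V)$. Then the image of $V$ attains $\alpha_k(a(t)u(\xi)\Lambda)$ for every $\xi\in[0,1]^R$, and Proposition~\ref{p:vector} applies.

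Otherwise, choose $V'\ne V$ with $d(V')<D^2d(V)$. The inequality $d(V\cap V')d(V+V')\le d(V)d(V')$ from \cite[Section 5]{EMM98} gives $\alpha_k\le D(\alpha_{k-i}\alpha_{k+i})^{1/2}$ for some $i\ge1$. In both cases we conclude that
\[
\mathcal A\alpha_k^\lambda\le c\,\alpha_k^\lambda+D^{2\lambda}\max_{1\le i\le\min(k,2m-k)}(\alpha_{k-i}\alpha_{k+i})^{\lambda/2}.
\]

For $0<\theta<1$ put $f=\sum_{k=0}^{2m}\theta^{k(2m-k)}\alpha_k^\lambda$. Then
\[
\theta^{k(2m-k)}(\alpha_{k-i}\alpha_{k+i})^{\lambda/2}\le\theta^{i^2}f\le\theta f.
\]
Since $c\ge1$, a small enough $\theta$ gives $\mathcal Af\le2cf$.

By \eqref{e:conj},
\[
a(t)u(\xi_H)\cdots a(t)u(\xi_1)=a(Ht)u\bigl(\xi_1+e^{-2t}\xi_2+\dots+e^{-2(H-1)t}\xi_H\bigr).
\]
The lattice $u(\xi)\Z^{2m}$ depends only on $\xi$ modulo $\Z^R$. Integrating first over $\xi_1$, we obtain
\[
\int_{[0,1]^R}f(a(Ht)u(\xi)\Z^{2m})\,d\xi=\mathcal A^Hf(\Z^{2m})\ll(2c)^H\le e^{(\omega+3\varepsilon)Ht}.
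\]
As $\alpha^\lambda\ll f$, this proves the proposition for $T=e^{Ht}$. Changing $T$ by a bounded factor changes $\alpha$ by a bounded factor, so the general case follows.
\end{proof}

\section{Proof of Proposition~\ref{p:vector}}\label{s:vector}

\subsection{Turning times}
Write $\R^{2m}=W^+\oplus W^-$, where $a(t)$ acts on $W^\pm$ by $e^{\pm t}$. Let $\pi^\pm$ be the two projections. We identify each of $W^\pm$ with $\R^m$.

Let $L$ be a subspace of dimension $k$. Choose an orthonormal basis $e_1,\dots,e_k$ of $L$ which diagonalizes the form $\|\pi^+\cdot\|^2$. This basis also diagonalizes $\|\pi^-\cdot\|^2$. Hence the vectors $a(t)e_i$ are mutually orthogonal for every $t$. Define the \emph{turning times} $\tau_i\in[-\infty,\infty]$ of $L$ by
\[
e^{2\tau_i}=\|\pi^-e_i\|/\|\pi^+e_i\|.
\]
Arranged in increasing order, they are continuous functions of $L$. The turning times of $a(t)L$ are $\tau_i-t$.

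We have $\|a(t)e_i\|\asymp\max(e^t\|\pi^+e_i\|,e^{-t}\|\pi^-e_i\|)$. So if $v$ spans $\bigwedge^kL$, then uniformly in $L$ and $t\ge0$,
\begin{equation}\label{e:growth}
\log\frac{\|a(t)v\|}{\|v\|}=\sum_{i=1}^k\int_0^t\operatorname{sgn}(r-\tau_i)\,dr+O(1).
\end{equation}

For $0\le\kappa\le k$ and $0<\Delta\le\infty$, let $\mathcal G(\kappa,\Delta)$ be the set of $L$ for which $\kappa$ of the turning times are at least $\Delta$ and the others are at most $-\Delta$. If this set is nonempty, then $\kappa\le m$, and so $m+k-2\kappa\ge0$. The members of $\mathcal G(\kappa,\infty)$ are the spaces $L^+\oplus L^-$ with $L^\pm\subset W^\pm$ and $\dim L^-=\kappa$.

\subsection{A dimension bound}

\begin{lem}\label{l:linear}
For every $b\ge1$ there is a finite $\Delta$ with the following property. For every $\kappa$ and every $L\in\mathcal G(\kappa,\Delta)$, the set
\[
\{\eta\in[-1,1]^R:\ u(\eta)L\in\mathcal G(\kappa,\Delta)\}
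\]
lies within distance $1/b$ of a linear subspace of dimension at most $(m+k-2\kappa)/\mu$.
\end{lem}

\begin{proof}
Suppose not. Then for some $\kappa$ there are counterexamples $L_j\in\mathcal G(\kappa,\Delta_j)$ with $\Delta_j\to\infty$. After passing to a subsequence, $L_j$ converges to some $L=L^+\oplus L^-$ in $\mathcal G(\kappa,\infty)$. Put
\[
U=\{\eta\in\R^R:\ C_\eta L^-\subset L^+\}.
\]
This is a linear subspace. Taking $X=L^-$ and $Y=(L^+)^\perp$ in the definition of $\nu$ gives
\[
\mu\dim U\le\nu(U)\le(m-\kappa)+(k-\kappa).
\]

Since $L_j$ is a counterexample, there is $\eta_j\in[-1,1]^R$, at distance at least $1/b$ from $U$, with $u(\eta_j)L_j\in\mathcal G(\kappa,\Delta_j)$. We may assume that $\eta_j\to\eta$. Then $\eta\notin U$ and $u(\eta)L\in\mathcal G(\kappa,\infty)$. But
\[
u(\eta)L\cap W^-=\{x\in L^-:\ C_\eta x\in L^+\},
\]
and this space has dimension $\kappa$ only if $\eta\in U$. This is a contradiction.
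\end{proof}

\subsection{Counting cubes}
Fix an integer $b\ge2$, to be chosen in terms of $\varepsilon$, and put $s=\frac12\log b$. Take $\Delta$ from Lemma~\ref{l:linear}. Increasing $\Delta$ preserves the conclusion of the lemma, so we may assume that $\Delta\ge s$. It suffices to treat $t=Hs$ with $H$ a positive integer.

Let $L$ be the subspace represented by $v$. For $\xi\in[0,1)^R$ and $0\le l<H$, give step $l$ the label $\kappa$ if $a(ls)u(\xi)L\in\mathcal G(\kappa,\Delta)$. If there is no such $\kappa$, call the step \emph{exceptional}.

A step $l$ is exceptional only if $ls$ is within $\Delta$ of a turning time $\tau_i$ of $u(\xi)L$. So there are at most $k(2\Delta/s+1)$ exceptional steps, whatever the value of $H$. The sequence of labels is determined by recording, for each $i$, the first $l$ with $\tau_i-ls<\Delta$ and the first $l$ with $\tau_i-ls\le-\Delta$. Hence at most $(H+1)^{2k}$ sequences occur.

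Fix one sequence $(\kappa_l)$, and let $\mathcal E$ be the set of $\xi$ which produce it. Write $\prod'$ for a product over the steps which are not exceptional. During such a step, the sum of the signs in \eqref{e:growth} equals $k-2\kappa_l$. Since $\|u(\xi)v\|\asymp\|v\|$, we have
\begin{equation}\label{e:size}
\|a(t)u(\xi)v\|^{-\lambda}\ll_b\|v\|^{-\lambda}\sideset{}{'}\prod_le^{-\lambda s(k-2\kappa_l)}\qquad(\xi\in\mathcal E).
\end{equation}

We now bound the measure of $\mathcal E$. Suppose that step $l$ is not exceptional, and consider a $b$-adic cube of side $b^{-l}$ containing a point $\xi_0\in\mathcal E$. Any point of $\mathcal E$ in this cube has the form $\xi=\xi_0+b^{-l}\eta$ with $|\eta|\le1$. By \eqref{e:conj},
\[
a(ls)u(\xi)L=u(\eta)\,a(ls)u(\xi_0)L.
\]
Both $a(ls)u(\xi)L$ and $a(ls)u(\xi_0)L$ belong to $\mathcal G(\kappa_l,\Delta)$. By Lemma~\ref{l:linear}, the set $\mathcal E$ therefore meets at most $c_0b^{(m+k-2\kappa_l)/\mu}$ of the subcubes of side $b^{-l-1}$. Here $c_0\ge1$ depends only on $R$.

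At an exceptional step we use the trivial bound $b^R$. Since $b^{1/\mu}=e^{\lambda s}$ and $b^{-HR}=e^{-2Rt}$, it follows that
\begin{equation}\label{e:measure}
\operatorname{vol}(\mathcal E)\ll_bc_0^He^{-2Rt}\sideset{}{'}\prod_le^{\lambda s(m+k-2\kappa_l)}.
\end{equation}

When \eqref{e:size} and \eqref{e:measure} are multiplied, the labels cancel. Summing over all sequences of labels gives
\[
\int_{[0,1]^R}\|a(t)u(\xi)v\|^{-\lambda}\,d\xi\ll_b(H+1)^{2k}c_0^He^{(\lambda m-2R)t}\|v\|^{-\lambda}.
\]
Finally, choose $b$ so large that $c_0\le e^{\varepsilon s/2}$. Then $(H+1)^{2k}c_0^H\ll_\varepsilon e^{\varepsilon t}$, and Proposition~\ref{p:vector} follows. \qed

\section{Sharpness and further examples}\label{s:ex}

Call a nonzero system \emph{balanced} if the matrices $\sum_iA_iA_i^*$ and $(\operatorname{tr}A_iA_j^*)_{i,j}$ are both scalar. By the theorem of Kempf and Ness \cite{KN79}, a system is semistable if and only if the closure of its complex orbit contains a balanced system.

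\begin{example}[Sharpness of the asymptotic formula]\label{x:sharp}
Take $R$ copies of $x_1x_2-x_3x_4$ in disjoint sets of variables. This system is balanced, and it has $n=4R$ and $\mu=4$. A box of side $T$ centred at the origin contains $\asymp T^{2R}(\log T)^R$ of its zeros. So Theorem~\ref{t:count} fails at $n=4R$ for every $R$.

By contrast, $R$ nonsingular quinary forms in disjoint sets of variables form a semistable system with $n=5R$. Its pencil contains forms of rank $5$, and the singular locus of its affine zero set has codimension $4$ in that set.
\end{example}

\begin{example}[Linear spaces]\label{x:frames}
Let $Q$ be semistable, and consider the forms $x_a^{\intercal}A_ix_b$, for $1\le a\le b\le\ell$, in $\ell$ vector variables. They span the same space as the forms with matrices $E\otimes A_i$, where $E$ runs over an orthonormal basis of the real symmetric $\ell\times\ell$ matrices. This construction takes balanced systems to balanced systems, so it preserves semistability. Theorem~\ref{t:count} therefore counts $\ell$-frames with prescribed Gram matrices whenever $n>2(\ell+1)R$. For $R=1$ this is the classical range $n\ge2\ell+3$ of Siegel and Weil; see \cite{W65}.
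\end{example}

\begin{example}[Smooth systems in general coordinates]\label{x:general}
Let $Q$ define a smooth complete intersection with $n\ge8R+2$, and put $m=4R+1$. By \cite[Lemma 5.1]{KY26}, the matrix $A_\xi$ has rank at least $n-R+1\ge m$ for every nonzero $\xi\in\C^R$. After a linear change of variables, an off-diagonal block has the form $C_\xi=Y^{\intercal}A_\xi Z$, where $Y$ and $Z$ are $n\times m$ matrices.

Fix $\xi\ne0$. The condition $\dim\ker A_\xi Z=c$ has codimension at least $c$ in $Z$. Given such a $Z$, the condition $\operatorname{corank}C_\xi\ge s$ has codimension at least $s-c$ in $Y$. A dimension count in the incidence variety now shows that \eqref{e:corank} holds for general $(Y,Z)$. This condition is unchanged by scaling the columns, and $\mathrm{SL}_n(\Z)$ is Zariski dense in $\mathrm{SL}_n$. Hence, after a general unimodular substitution, Theorem~\ref{t:primes} applies with all the variables prime.
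\end{example}

\begin{thebibliography}{KKLM17}
\bibitem[B62]{B62} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.
\bibitem[CM14]{CM14} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. 198 (2014).
\bibitem[DFSU24]{DFSU24} T. Das, L. Fishman, D. Simmons and M. Urba\'nski, \emph{A variational principle in the parametric geometry of numbers}, Adv. Math. 437 (2024).
\bibitem[D15]{D15} R. Dietmann, \emph{Weyl's inequality and systems of forms}, Q. J. Math. 66 (2015).
\bibitem[DW26]{DW26} R. Dietmann and T. D. Wooley, \emph{Systems of cubic forms: semistability, minimal models and local solubility}, arXiv:2612.43720.
\bibitem[EMM98]{EMM98} A. Eskin, G. Margulis and S. Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. 147 (1998).
\bibitem[FR04]{FR04} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004).
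\bibitem[G25]{G25} B. Green, \emph{Quadratic forms in 8 prime variables}, Geom. Funct. Anal. 35 (2025), 1587--1637.
\bibitem[KKLM17]{KKLM17} S. Kadyrov, D. Kleinbock, E. Lindenstrauss and G. Margulis, \emph{Singular systems of linear forms and non-escape of mass in the space of lattices}, J. Anal. Math. 133 (2017).
\bibitem[K78]{K78} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[KN79]{KN79} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979.
\bibitem[KY26]{KY26} W. Kim and K. Yeon, \emph{On systems of quadratic forms in many variables}, arXiv:2611.40098.
\bibitem[L11]{L11} J. Liu, \emph{Integral points on quadrics with prime coordinates}, Monatsh. Math. 164 (2011).
\bibitem[LZ23]{LZ23} J. Liu and L. Zhao, \emph{On forms in prime variables}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem[Q26]{Q26} \emph{Quadratic forms in seven prime variables}, arXiv:2612.23857.
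\bibitem[RM18]{RM18} S. L. Rydin Myerson, \emph{Quadratic forms and systems of forms in many variables}, Invent. Math. 213 (2018).
\bibitem[S15]{S15} D. Schindler, \emph{A variant of Weyl's inequality for systems of forms and applications}, in Advances in the Theory of Numbers, Fields Inst. Commun. 77, 2015.
\bibitem[W65]{W65} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965).
\bibitem[Z16]{Z16} L. Zhao, \emph{The quadratic form in nine prime variables}, Nagoya Math. J. 223 (2016).
\end{thebibliography}
\end{document}
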